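\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{Weyl's law for Dirichlet eigenvalues of real analytic H\"ormander operators:\\ a subanalytic geometry approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Dirichlet eigenvalues of a H\"ormander operator $\triangle_X$ generated by real analytic vector fields. On every bounded subanalytic open set we prove Weyl's law $N(\lambda)\sim C\lambda^{Q/2}(\ln\lambda)^{d}$, with $C>0$, $Q$ rational and $d\in\{0,\dots,n\}$. No homogeneity or equiregularity is assumed, and the boundary may be characteristic and may meet the singular set in any way. For homogeneous H\"ormander operators the law also holds on every bounded $C^\infty$ domain containing the origin, and it can fail on $C^l$ domains for every finite $l$. Finally, we show that the Dirichlet analogue of the Fefferman--Phong estimate is false, even on a Euclidean ball, and we give its correct form on subanalytic sets.
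\end{abstract}

\section{Introduction and main results}

Let $n\ge2$, and let $X=(X_1,\dots,X_m)$ be real vector fields on an open set $U\subset\R^n$. Throughout the paper we assume:
\begin{enumerate}
\item[(A.1)] The coefficients of $X_1,\dots,X_m$ are real analytic.
\item[(A.2)] The fields and their iterated commutators span $\R^n$ at every point of $U$.
\end{enumerate}
Put $\triangle_X=-\sum_jX_j^*X_j$. For a non-empty open set $\Omega\Subset U$, let $H^1_{X,0}(\Omega)$ be the closure of $C_0^\infty(\Omega)$ in the norm $(\|u\|_{L^2}^2+\|Xu\|_{L^2}^2)^{1/2}$. The problem
\[
-\triangle_Xu=\lambda u,\qquad u\in H^1_{X,0}(\Omega),
\]
has eigenvalues $\lambda_1\le\lambda_2\le\cdots\to+\infty$, with orthonormal eigenfunctions $\phi_k$. We write $N(\lambda)=\#\{k:\lambda_k\le\lambda\}$ for the counting function, $h_\Omega$ for the Dirichlet heat kernel, and
\[
\Theta_\Omega(t)=\sum_ke^{-t\lambda_k}=\int_\Omega h_\Omega(x,x,t)\,dx
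\]
for the heat trace. The subunit distance is $d_X$, and its balls are $B(x,r)$.

Our class contains the \emph{homogeneous H\"ormander vector fields} of \cite{CCL}. These are linearly independent H\"ormander fields on $\R^n$ that are homogeneous of degree one for dilations $\delta_t(x)=(t^{\alpha_1}x_1,\dots,t^{\alpha_n}x_n)$ with integers $1=\alpha_1\le\dots\le\alpha_n$. Their coefficients are polynomials.

M\'etivier \cite{Met} proved Weyl's law in the equiregular case. Chen and Chen \cite{CC} extended it to the case where the pointwise homogeneous dimension is maximal on a set of positive measure. On a closed manifold, Fefferman and Phong \cite{FP} determined the order of $N(\lambda)$ in general. The Dirichlet analogue of their estimate would read
\begin{equation}\label{FP}
N(\lambda)\approx\int_\Omega\frac{dx}{|B(x,\lambda^{-1/2})|},
\end{equation}
and its validity is described in \cite{CCL} as a longstanding open problem. Chen, Chen and Li \cite{CCL} proved \eqref{FP} for homogeneous fields on bounded domains containing the origin. By resolution of singularities they deduced
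\begin{equation}\label{CCL}
N(\lambda)\approx\lambda^{Q_0/2}(\ln\lambda)^{d_0},\qquad \lambda_k\approx k^{2/Q_0}(\ln k)^{-2d_0/Q_0},
\end{equation}
where $Q_0\in\mathbb Q$ and the integer $d_0\ge0$ depend only on $X$.

The closest exact result is due to Colin de Verdi\`ere, Hillairet and Tr\'elat \cite[Theorem II.2]{CHT}. For a real analytic sub-Riemannian structure on a closed manifold, they obtain $N(\lambda)\sim C\lambda^\gamma(\ln\lambda)^k$ and a local Weyl law. They also show that other growth rates occur for non-analytic fields. Since heat asymptotics are local, their theorem describes $h_\Omega$ on compact subsets of $\Omega$. It does not determine the contribution of the boundary. That contribution can be of leading order, and can even change the exponents, because eigenfunctions may concentrate on a singular set that meets $\partial\Omega$. For Baouendi--Grushin operators, Frank and Helffer \cite{FH} recently treated arbitrary open sets in the regime where no such concentration occurs.

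Two questions therefore remain. \emph{Can \eqref{CCL} be sharpened to an asymptotic equality? What happens without homogeneity, or when the worst singularities of $X$ lie on $\partial\Omega$?} We answer both for subanalytic sets, a class that includes all bounded semialgebraic open sets and all bounded domains with real analytic boundary. In the setting of \cite{CCL} we also find how smooth the boundary has to be.

\emph{\textbf{Notations.}} We write $f\approx g$ if $f/g$ stays between two positive constants, and $f\sim g$ if $f/g\to1$. The constants $c,C>0$ may change from line to line. The open Euclidean ball of radius $\delta$ about $0$ is $\B_\delta$, and $\B=\B_1$. Euclidean and Hausdorff distances are denoted by $\dist$ and $d_H$.

Our first result replaces \eqref{FP}.

\begin{theorem}\label{thm1}
Let $\Omega\Subset U$ be a non-empty subanalytic open set. Then
\[
\Theta_\Omega(r^2)\approx\int_{\{x\in\Omega:\ d_X(x,\partial\Omega)>r\}}\frac{dx}{|B(x,r)|}\qquad\text{as }r\to0^+.
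\]
\end{theorem}

The second is Weyl's law, together with its local version.

\begin{theorem}\label{thm2}
Let $\Omega\Subset U$ be a non-empty subanalytic open set. The integral in Theorem \ref{thm1} is $\approx r^{-Q_\Omega}|\ln r|^{d_\Omega}$ for a rational number $Q_\Omega\ge n$ and an integer $0\le d_\Omega\le n$. There is a finite non-zero measure $\mu_\Omega$ on $\overline\Omega$ such that
\begin{equation}\label{local}
\lim_{\lambda\to+\infty}\frac1{\lambda^{Q_\Omega/2}(\ln\lambda)^{d_\Omega}}\sum_{\lambda_k\le\lambda}\int_\Omega f\phi_k^2\,dx=\int f\,d\mu_\Omega\qquad\forall f\in C(\overline\Omega).
\end{equation}
In particular, with $C_\Omega=\mu_\Omega(\overline\Omega)>0$,
\begin{equation}\label{weyl}
N(\lambda)\sim C_\Omega\lambda^{Q_\Omega/2}(\ln\lambda)^{d_\Omega},\qquad
\lambda_k\sim\left(\frac{(Q_\Omega/2)^{d_\Omega}}{C_\Omega}\,\frac{k}{(\ln k)^{d_\Omega}}\right)^{2/Q_\Omega}.
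\end{equation}
\end{theorem}

Smooth boundaries are allowed when the strongest degeneracy also occurs inside $\Omega$.

\begin{theorem}\label{thm3}
Let $\Omega\Subset U$ be subanalytic or have $C^\infty$ boundary. Suppose that there are a compact set $K_0\subset\Omega$ and a neighbourhood $U_0$ of $\overline\Omega$ such that
\begin{equation}\label{int}
\int_{U_0}\frac{dx}{|B(x,r)|}\le C\int_{K_0}\frac{dx}{|B(x,r)|}\qquad\text{for small }r.
\end{equation}
Then \eqref{local} and \eqref{weyl} hold, and the indexes are determined by $\int_\Omega|B(x,r)|^{-1}dx\approx r^{-Q_\Omega}|\ln r|^{d_\Omega}$.

If $X$ is homogeneous and $0\in\Omega$, then \eqref{int} holds automatically and $(Q_\Omega,d_\Omega)=(Q_0,d_0)$.
\end{theorem}

The last theorem shows that the hypotheses on $\Omega$ are needed. All its vector fields are homogeneous.

\begin{theorem}\label{thm4}
\leavevmode
\begin{enumerate}
\item[(a)] Let $X=(\partial_1,\partial_2,x_1x_2\partial_3)$. For every integer $l\ge1$ there is a bounded $C^l$ domain containing the origin for which $N(\lambda)/(\lambda^{Q_0/2}(\ln\lambda)^{d_0})$ has no limit.
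\item[(b)] Let $X=(\partial_1,\,x_1^2\partial_2,\,(x_1^6+x_2^2)^2\partial_3)$, and let $\Omega$ be the unit ball centred at $(0,1,0)$. Then $N(\lambda)=O(\lambda^{9/2})$, while the integral in \eqref{FP} is at least $c\lambda^{11/2}$. Hence \eqref{FP} is false.
\item[(c)] Let $X=(\partial_1,x_1^2\partial_2)$. There is a bounded $C^\infty$ domain with $\Theta_\Omega(t)\approx t^{-3/2}|\ln t|^{-1/2}$. Hence \eqref{int} cannot be omitted for smooth domains.
\end{enumerate}
\end{theorem}

\begin{remark}
We prove that the constant $C_\Omega$ exists and is positive. We do not obtain a closed formula for it, or a remainder estimate.
\end{remark}

\begin{remark}
The use of subanalytic geometry for sub-Riemannian Weyl laws comes from \cite{CHT}. Monomial charts and polyhedra were used for $\int|B(x,r)|^{-1}dx$ in \cite{CCL}, and Section \ref{s42} builds on that idea. Our main tool is Proposition \ref{stab}: in a subanalytic family, the rescaled Dirichlet problem depends continuously on the complement of the domain in the Hausdorff distance. It is a statement of Mosco convergence \cite{Mos}, in the spirit of \v{S}ver\'ak's theorem for planar domains \cite{Sve}. It lets us approximate the normalized Dirichlet heat kernel by subanalytic functions, so no heat kernel expansion is needed.
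\end{remark}

Section \ref{s2} collects facts on scaling maps and subanalytic sets. Section \ref{s3} studies the Dirichlet heat kernel, and Section \ref{s4} the integrals that result. Theorems \ref{thm1}--\ref{thm3} are proved in Section \ref{s5}. The examples of Section \ref{s6} prove Theorem \ref{thm4}.

\section{Preliminaries}\label{s2}

\subsection{Subunit balls and scaling maps}

Fix a finite union $U_0$ of open balls with $\overline\Omega\subset U_0\Subset U$. When \eqref{int} is assumed, we take $U_0$ small enough to satisfy it. Choose $s$ such that the commutators $Y_1,Y_2,\dots$ of length at most $s$ span $\R^n$ near $\overline{U_0}$, and let $d(Y_i)$ be the length of $Y_i$. For $I=(i_1,\dots,i_n)$ put
\[
\lambda_I=\det(Y_{i_1},\dots,Y_{i_n}),\qquad d(I)=\sum_jd(Y_{i_j}),\qquad \Lambda(x,r)=\sum_I|\lambda_I(x)|r^{d(I)}.
\]
For $x\in\overline{U_0}$ and $r\le1\le L$ we have
\begin{equation}\label{Lam}
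cr^{ns}\le\Lambda(x,r)\le Cr^n,\qquad \Lambda(x,r)\le\Lambda(x,Lr)\le L^{ns}\Lambda(x,r).
\end{equation}
Given $(x,R)$, let $I$ be the lexicographically first tuple that maximizes $|\lambda_I(x)|R^{d(I)}$. With a small constant $\eta_0>0$, set
\[
\Phi_{x,R}(u)=\exp\Big(\eta_0\sum_{j=1}^nu_jR^{d(Y_{i_j})}Y_{i_j}\Big)(x).
\]
The following is due to Nagel, Stein and Wainger \cite{NSW}. For the uniform bounds in (2), see Street \cite[Section 4]{Str}.

\begin{proposition}\label{scal}
There are $\eta_0,R_0>0$ such that the following hold uniformly for $x\in\overline{U_0}$ and $0<R\le R_0$, with $\Phi=\Phi_{x,R}$.
\begin{enumerate}
\item[(1)] $|B(x,R)|\approx\Lambda(x,R)$. The map $\Phi$ is a diffeomorphism of $\B_2$ onto an open subset of $U$, and $J:=|\det D\Phi|/\Lambda(x,R)\approx1$.
\item[(2)] The fields $Z_j:=\Phi^*(RX_j)$ are bounded in $C^k(\B_2)$ for every $k$. At each point, some $n$ of their commutators of length at most $s$ have determinant of modulus at least $c$.
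\item[(3)] $B(x,c\delta R)\subset\Phi(\B_\delta)\subset B(x,C\delta^{1/s}R)$ for $0<\delta\le2$.
\end{enumerate}
\end{proposition}

The first inclusion in (3) follows from (2), since a subunit path of length $\rho$ in $\Phi(\B_2)$ lifts to a path of Euclidean length at most $C\rho/R$. The second is the equivalence of metrics in \cite{NSW}.

We need two further bounds. For $\widetilde Y=\Phi^*(R^{d(Y_i)}Y_i)$ we have $\operatorname{div}\widetilde Y+\widetilde Y\ln J=R^{d(Y_i)}(\operatorname{div}Y_i)\circ\Phi$, so (2) gives $|\nabla J|\le C$. Also $\|D\Phi\|\le C$, so (1) and \eqref{Lam} give
\begin{equation}\label{inv}
\|(D\Phi)^{-1}\|\le CR^{-ns}.
\end{equation}

\subsection{Subanalytic sets and their integrals}

\emph{Subanalytic} will mean globally subanalytic, that is, definable in the o-minimal structure $\R_{\rm an}$. For bounded sets this is the usual notion. A \emph{subanalytic family} is the family of fibres of one subanalytic set. We use these standard facts \cite{BM,DM}.
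\begin{itemize}
\item First-order definitions preserve subanalyticity.
\item A subanalytic set $A$ has a finite analytic stratification, and $\dim(\overline A\setminus A)<\dim A$. If $A$ is bounded and $\dim A\le k$, its $k$-dimensional Hausdorff measure is finite.
\item The members of a subanalytic family have a bounded number of connected components.
\item A Hausdorff limit of uniformly bounded compact members of a subanalytic family is subanalytic \cite{MS,LS}.
\end{itemize}
The map $(x,v)\mapsto\exp(\sum v_iY_i)(x)$ is analytic near $\overline{U_0}\times\{0\}$. Hence, for $R_0$ small, $\Phi_{x,R}$, $Z_j$ and $J$ are subanalytic jointly in all variables. So are the local flows $\exp(\sigma Z_j)=\Phi^{-1}\circ\exp(\sigma RX_j)\circ\Phi$. This is where (A.1) enters.

The next lemma is well known.

\begin{lemma}\label{tube}
Let $\{A_p\}$ be a subanalytic family of subsets of a fixed ball in $\R^k$. Then
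\[
|\{z\in A_p:\dist(z,\R^k\setminus A_p)\le\eta\}|\le C\eta\qquad\text{for all $p$ and all }\eta>0.
\]
\end{lemma}
\begin{proof}
Put $A^0=A_p$ and $A^j=\{z:z+[-2\eta,2\eta]e_j\subset A^{j-1}\}$. These sets form subanalytic families in $(p,\eta)$. So each line parallel to $e_j$ meets $A^{j-1}$ in a bounded number of intervals, and $|A^{j-1}\setminus A^j|\le C\eta$. The set in the statement lies in $A^0\setminus A^k$.
\end{proof}

\begin{lemma}\label{clr}
Let $\varphi(x,r)$ be subanalytic and integrable in $x$ for all small $r>0$, and put $v(r)=\int\varphi(x,r)dx$. Either $v(r)=0$ for all small $r$, or $v(r)\sim ar^{-Q}|\ln r|^d$ with $a\ne0$, $Q\in\mathbb Q$ and an integer $d\ge0$. In particular, if $W(r)=r^{-Q'}|\ln r|^{d'}$ and $v=O(W)$, then $v/W$ has a finite limit as $r\to0^+$.
\end{lemma}
\begin{proof}
By the theorem of Comte, Lion and Rolin \cite{CLR} (see also \cite[Theorem 1.3]{CM}), $v$ is a polynomial in subanalytic functions of $r$ and logarithms of positive subanalytic functions of $r$. Subanalytic functions of one variable have convergent Puiseux expansions. So for small $r$, $v$ is a polynomial in $\ln r$ whose coefficients are convergent Puiseux series.
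\end{proof}

\section{Estimates of the subelliptic Dirichlet heat kernel}\label{s3}

\subsection{Gaussian bounds and localization}

Regard a neighbourhood of $\overline{U_0}$ as part of a large flat torus $M$. Cut off the $X_j$ away from $\overline{U_0}$, and add cut-off coordinate fields there. This gives a smooth H\"ormander system on $M$, and changes neither $h_\Omega$ nor the small balls centred in $\overline{U_0}$. Let $h$ be its heat kernel. For open $D\subset M$, let $h_D$ be the Dirichlet kernel, extended by zero. It is smooth in $D\times D\times\R^+$ and increases with $D$. By \cite{JS,SC}, for $t\le1$,
\begin{equation}\label{gauss}
0\le h_D(x,y,t)\le h(x,y,t)\le\frac{Ce^{-cd_X(x,y)^2/t}}{|B(x,\sqrt t)|},\qquad h(x,x,t)\ge\frac c{|B(x,\sqrt t)|}.
\end{equation}

Let $x\in\overline{U_0}$ and $L\ge1$, and let $G\supset B(x,Lr)$ be open. The kernel $h_D$ is the density of the diffusion killed on leaving $D$ \cite[Section 4.4]{FOT}. Hence $h_D-h_{D\cap G}\le h-h_G$. By the strong Markov property, $(h-h_G)(x,x,r^2)$ is at most the supremum of $h(z,x,t)$ over $d_X(x,z)\ge Lr$ and $t\le r^2$. With \eqref{gauss} and \eqref{Lam} this gives, as in \cite[Proposition 3.7]{CCL},
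\begin{equation}\label{loc}
0\le h_D(x,x,r^2)-h_{D\cap G}(x,x,r^2)\le\frac{Ce^{-cL^2}}{\Lambda(x,r)}.
\end{equation}
Taking $D=M$, we find $L_0\ge1$ such that
\begin{equation}\label{low}
h_\Omega(x,x,r^2)\ge c/\Lambda(x,r)\qquad\text{whenever }B(x,L_0r)\subset\Omega.
\end{equation}
Finally, the parabolic Harnack inequality \cite{SC} and \eqref{gauss} give $\alpha>0$ with the following property. If $B(x,\delta r)\subset D$, $\delta\le1$, and $y,z\in B(x,\kappa r)$ with $\kappa\le\delta/4$, then
\begin{equation}\label{hol}
|h_D(y,z,r^2)-h_D(x,x,r^2)|\le C(\kappa/\delta)^\alpha/\Lambda(x,r).
\end{equation}

\subsection{Rescaled domains and the boundary layer}

For an open set $O\subset\R^n$ define
\[
D_O(x,R)=\B\cap\Phi_{x,R}^{-1}(O),\qquad K_O(x,R)=\overline\B\setminus D_O(x,R),\qquad b_O(x,R)=\dist(0,K_O(x,R)).
\]
We write $b=b_\Omega$. This function takes values in $[0,1]$ and vanishes for $x\notin\Omega$. Unlike $d_X(\cdot,\partial\Omega)$, it is always subanalytic when $\Omega$ is. For $x\in\Omega$, Proposition \ref{scal}(3) gives
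\begin{equation}\label{bd}
d_X(x,\partial\Omega)\ge c\,b(x,r)\,r,\qquad\text{and}\qquad d_X(x,\partial\Omega)\le C\,b(x,r)^{1/s}r\quad\text{if }b(x,r)<1.
\end{equation}

If $\partial\Omega$ is $C^\infty$, write $\Omega=\{g>0\}$, where $g\in C^\infty(\R^n)$ is constant outside a compact set and $\nabla g\ne0$ on $\{g=0\}$. Put $N_0=ns+2$. Let $\mathcal P$ be the space of polynomials of degree at most $N_0$, with any norm, and let $T(x)\in\mathcal P$ be the Taylor polynomial of $g$ at $x$.

\begin{lemma}\label{poly}
Let $\partial\Omega$ be $C^\infty$ and $L\ge1$. For $r$ small enough, the following holds whenever $x\in\overline{U_0}$, $r\le R\le Lr$ and $|p-T(x)|\le r^{N_0+1}$. The sets $O_\pm=\{p\pm r^{N_0}>0\}$ satisfy, at $(x,R)$,
\[
K_{O_+}\subset K_\Omega\subset K_{O_-},\qquad d_H(K_{O_+},K_{O_-})\le r.
\]
\end{lemma}
\begin{proof}
On $\Phi(\B_2)$ we have $|g-p|\le C_Lr^{N_0+1}<r^{N_0}$, which gives the inclusions. Let $u\in K_{O_-}$ with $|u|<1$. Then $g(\Phi(u))\le2r^{N_0}$. Since $\nabla g\neq0$ on $\{g=0\}$, there is $z$ with $|z-\Phi(u)|\le Cr^{N_0}$ and $g(z)\le-2r^{N_0}$. By \eqref{inv}, $z=\Phi(u')$ with $|u'-u|\le Cr^2\le r$, and $z\notin O_+$. So either $u'\in K_{O_+}$, or the segment $[u,u']$ meets $\partial\B\subset K_{O_+}$.
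\end{proof}

The boundary layer turns out to be small compared with the heat trace itself. It need not be small compared with the integral in \eqref{FP} if one only uses the bound \eqref{gauss}, so we argue with operators.

\begin{proposition}\label{layer}
Let $\Omega$ be subanalytic or have $C^\infty$ boundary. For every $\eps>0$ there is $\delta\in(0,\frac12)$ such that, for small $r$,
\[
\int_Eh_\Omega(x,x,r^2)\,dx\le\eps\,\Theta_\Omega(r^2/2),\qquad E=\{x\in\Omega:b(x,r)\le2\delta\}.
\]
\end{proposition}
\begin{proof}
Let $P$ be the Dirichlet heat semigroup of $\Omega$ at time $r^2/4$. In terms of the Hilbert--Schmidt norm, the integral equals
\[
\|1_EP^2\|_{HS}^2\le\|1_EP\|^2\,\|P\|_{HS}^2=\|1_EP\|^2\,\Theta_\Omega(r^2/2).
\]
Since $\int_E(Pv)^2\le\int_EP(v^2)=\int v^2P1_E$, we have $\|1_EP\|^2\le\sup_\Omega P1_E$. By \eqref{gauss} and doubling, for $y\in\Omega$ and $L\ge1$,
\[
P1_E(y)\le Ce^{-cL^2}+C\,|E\cap B(y,Lr)|/\Lambda(y,r).
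\]
Choose $R=C_1Lr$ with $B(y,3Lr)\subset\Phi_{y,R}(\B)$. By \eqref{bd}, each $z\in E\cap B(y,Lr)$ is joined to $\partial\Omega$ by a subunit path of length at most $C\delta^{1/s}r$. For small $\delta$ this path stays in the chart. So $\Phi_{y,R}^{-1}(z)$ lies in $D_\Omega(y,R)$, within distance $C\delta^{1/s}$ of $K_\Omega(y,R)$.

The set of such points has measure at most $C(\delta^{1/s}+r)$. In the subanalytic case this is Lemma \ref{tube}. In the smooth case, use Lemma \ref{poly} with $p=T(y)$ and apply Lemma \ref{tube} to $D_{O_+}$. Therefore $P1_E(y)\le Ce^{-cL^2}+CL^{ns}(\delta^{1/s}+r)$. Choose $L$ large, then $\delta$ and $r$ small.
\end{proof}

\subsection{Stability of the rescaled Dirichlet problems}

Let $Z$, $J$ and $D=D_O$ be the data at $(x,R)$. Let $\mathcal L$ be the operator in $L^2(D,J\,du)$ defined by the form $\int|Zv|^2J\,du$ on $H^1_{Z,0}(D)$. Functions on $D$ are extended by zero, and operators on $L^2(D)$ act on $L^2(\B)$ after restriction. Fix $\tau>0$ and $0<\kappa<1$, and put
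\[
F_O(x,R)=\Big(\int_{\B_\kappa}J\,du\Big)^{-2}\int_{\B_\kappa}\big(e^{-\tau\mathcal L}1_{\B_\kappa}\big)J\,du.
\]
By a change of variables, with $G=\Phi_{x,R}(\B)$,
\begin{equation}\label{mean}
F_O(x,R)=\Lambda(x,R)\times\big(\text{the mean of }h_{O\cap G}(\cdot,\cdot,\tau R^2)\text{ over }\Phi_{x,R}(\B_\kappa)^2\big).
\end{equation}
In particular $F_O$ increases with $O$.

Now let $\{O_p\}$ be a subanalytic family of open sets. For $\omega=(x,R,p)$, write $Z^\omega$, $J^\omega$, $K^\omega$ and $F(\omega)$ for the objects attached to $O_p$ at $(x,R)$. Define the pseudometric
\[
\varrho(\omega,\omega')=\sup_{\B_{3/2}}\big(|Z^\omega-Z^{\omega'}|+|J^\omega-J^{\omega'}|\big)+d_H(K^\omega,K^{\omega'}).
\]

\begin{proposition}\label{stab}
$F$ is uniformly continuous with respect to $\varrho$. It is a uniform limit of subanalytic functions that take finitely many values.
\end{proposition}
\begin{proof}
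The function $\varrho$ is subanalytic. The parameter space is totally bounded for $\varrho$, by the theorems of Arzel\`a--Ascoli and Blaschke. So it can be partitioned into finitely many subanalytic sets of arbitrarily small diameter, and the second assertion follows from the first. For the first, by total boundedness it suffices to show that $F(\omega_k)$ converges for every Cauchy sequence $\omega_k$. Write $Z^k,J_k,D_k,K_k,\mathcal L_k$ for its data.

\emph{Step 1: the limit.} By Proposition \ref{scal}, $Z^k\to Z$ in $C^\infty(\overline\B_{3/2})$, and $Z$ satisfies H\"ormander's condition. Also $J_k\to J\approx1$ uniformly, and $\eta_k:=d_H(K_k,K)\to0$ for a compact set $K\supset\partial\B$. Put $D=\overline\B\setminus K$. The set $K$ and the graph of $Z$ are subanalytic, because they are Hausdorff limits.

Outside a subanalytic set of dimension at most $n-2$, the boundary $\partial D$ is locally an analytic hypersurface. The points of this hypersurface at which all $Z_j$ are tangent form a subanalytic set. It has empty interior in the hypersurface, since otherwise all commutators would be tangent on an open piece. Thus there is a compact subanalytic $S\subset\partial D$ with $\dim S\le n-2$ such that, near each point of $\partial D\setminus S$, the set $\partial D$ is an analytic hypersurface transversal to some $Z_j$.

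In Steps 2 and 3 we prove:
\begin{quote}
$(*)$ If $v_k\in H^1_{Z^k,0}(D_k)$, $\|Z^kv_k\|_{L^2}\le C$ and $v_k\rightharpoonup v$ in $L^2$, then $Z^kv_k\rightharpoonup Zv$ in $L^2$ and $v\in H^1_{Z,0}(D)$.
\end{quote}
By density we may assume $v_k\in C_0^\infty(D_k)$. Integration by parts against $C_0^\infty(\B_{3/2})$ gives $Z^kv_k\rightharpoonup Zv$. Every point of $K\cap D_k$ is within $\eta_k$ of $K_k$, so $|K\cap D_k|\to0$ by Lemma \ref{tube}. Hence $v=0$ almost everywhere outside $D$.

\emph{Step 2: decay of $v$ at $\partial D\setminus S$.} Take a point of $\partial D\setminus S$ at which, say, $Z_1$ is transversal. Let $\gamma$ be an analytic parametrization of $\partial D$ around this point, defined near the closure of a small ball $\mathcal Y\subset\R^{n-1}$. Put
\[
\Psi_k(y,\sigma)=\exp(\sigma Z_1^k)(\gamma(y)),\qquad \Psi(y,\sigma)=\exp(\sigma Z_1)(\gamma(y)).
\]
If $\mathcal Y$ and $\eps_0$ are small, then near $\overline{\mathcal Y}\times[-\eps_0,\eps_0]$ the map $\Psi$ is a diffeomorphism and $\Psi_k\to\Psi$ in $C^1$. Fix $0<\eps<\eps_0$, and let
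\[
E_k=\{y\in\mathcal Y:\ \Psi_k(y,\sigma)\in K_k\text{ for some }|\sigma|<\eps\}.
\]
These sets belong to one subanalytic family. Each point $\gamma(y)=\Psi_k(y,0)$ lies in $K$, so it is within $\eta_k$ of $K_k$. Hence, for large $k$, each $y\in\mathcal Y\setminus E_k$ is within $C\eta_k$ of $E_k\cup\partial\mathcal Y$. Lemma \ref{tube} gives $|\mathcal Y\setminus E_k|\to0$.

For $y\in E_k$, the function $v_k(\Psi_k(y,\cdot))$ vanishes somewhere in $(-\eps,\eps)$, and its derivative is $(Z_1^kv_k)\circ\Psi_k$. The one-dimensional Poincar\'e inequality yields
\[
\int_{G_k}v_k^2\le C\eps^2\|Z^k_1v_k\|_{L^2}^2\le C\eps^2,\qquad G_k=\Psi_k(E_k\times(-\eps,\eps)).
\]
The indicator of $G_k$ converges in measure to that of $G_\infty=\Psi(\mathcal Y\times(-\eps,\eps))$. So $1_{G_k}v_k\rightharpoonup1_{G_\infty}v$, and $\int_{G_\infty}v^2\le C\eps^2$. By a finite covering, for every compact set $A$ disjoint from $S$ and all small $\eps$,
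\begin{equation}\label{hardy}
\int_{\{u\in A:\ \dist(u,\partial D)<\eps\}}v^2\le C_A\eps^2.
\end{equation}

\emph{Step 3: $v\in H^1_{Z,0}(D)$.} We use three facts. Truncation does not increase $|Zv|$. A function of compact support in $D$ with $w,Zw\in L^2$ belongs to $H^1_{Z,0}(D)$ (for these two see \cite[Section 2.5]{CCL}). Finally, $H^1_{Z,0}(D)$ contains the $L^2$-limit of any of its bounded sequences, by weak compactness.

Truncation preserves \eqref{hardy}, so we may assume that $v$ is bounded. The set $S$ has finite $(n-2)$-dimensional Hausdorff measure, hence zero Euclidean $2$-capacity \cite[Section 4.7]{EG}. So there are smooth functions $0\le\zeta_i\le1$, equal to $1$ near $S$, with $\zeta_i\to0$ in $H^1(\R^n)$. Put $w_i=(1-\zeta_i)v$ and
\[
w_{i,\eps}(u)=w_i(u)\,\min\{1,(\dist(u,\R^n\setminus D)/\eps-1)_+\}.
\]
The function $w_{i,\eps}$ has compact support in $D$ and tends to $w_i$ in $L^2$ as $\eps\to0$. By \eqref{hardy}, $Zw_{i,\eps}$ stays bounded in $L^2$. Hence $w_i\in H^1_{Z,0}(D)$. Next, $w_i\to v$ in $L^2$, and $Zw_i=(1-\zeta_i)Zv-vZ\zeta_i$ is bounded in $L^2$. This proves $(*)$.

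\emph{Step 4: convergence of the semigroups.} Let $\mathcal L$ be the operator attached to $(Z,J,D)$. For $f\in L^2(\B)$ put $v_k=(1+\mathcal L_k)^{-1}f$. By $(*)$, every weak limit point $v$ of this sequence lies in $H^1_{Z,0}(D)$. Each $\varphi\in C_0^\infty(D)$ belongs to $C_0^\infty(D_k)$ for large $k$. Testing the equation with $\varphi$ gives $v=(1+\mathcal L)^{-1}f$. Moreover,
\[
\int(v_k^2+|Z^kv_k|^2)J_k=\int fv_kJ_k\longrightarrow\int fvJ=\int(v^2+|Zv|^2)J,
\]
so $v_k\to v$ strongly in $L^2$. Thus the resolvents converge strongly.

The function $\xi\mapsto e^{-\tau(1/\xi-1)}$ is continuous on $[0,1]$ and vanishes at $0$. Approximate it uniformly by polynomials. As the norms of $L^2(J_kdu)$ are uniformly equivalent, we get $e^{-\tau\mathcal L_k}\to e^{-\tau\mathcal L}$ strongly. Hence $F(\omega_k)$ converges.
\end{proof}

\subsection{Subanalytic approximation of the heat kernel}

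Let $\chi_\delta(b)=\min\{1,(b/\delta-1)_+\}$, which is $0$ for $b\le\delta$ and $1$ for $b\ge2\delta$. Define the bounded function
\[
H_\delta(x,r)=\chi_\delta(b(x,r))\,\Lambda(x,r)\,h_\Omega(x,x,r^2).
\]

\begin{proposition}\label{approx}
Let $\eps>0$ and $0<\delta<\frac12$. The following hold for $x\in\overline{U_0}$ and small $r$.
\begin{enumerate}
\item[(i)] If $\Omega$ is subanalytic, there is a bounded subanalytic function $\Gamma(x,r)$ with $|H_\delta-\Gamma|\le\eps1_{\{b>\delta\}}$.
\item[(ii)] If $\partial\Omega$ is $C^\infty$, there is a bounded subanalytic function $\Gamma(x,r,p)$ with $|H_\delta(x,r)-\Gamma(x,r,p)|\le\eps$ whenever $|p-T(x)|\le r^{N_0+1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $L$ large, $R=Lr$, $\tau=L^{-2}$ and $G=\Phi_{x,R}(\B)$, so that $G\supset B(x,cLr)$. If $b(x,r)>\delta$, then $B(x,c\delta r)\subset\Omega\cap G$. Also $\Phi_{x,R}(\B_\kappa)\subset B(x,C\kappa^{1/s}Lr)$. So for small $\kappa$, \eqref{loc}, \eqref{hol} and \eqref{mean} give
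\[
\Big|H_\delta(x,r)-\chi_\delta(b)\frac{\Lambda(x,r)}{\Lambda(x,Lr)}F_\Omega(x,Lr)\Big|\le C\big(e^{-cL^2}+(\kappa^{1/s}L/\delta)^\alpha\big)1_{\{b>\delta\}}.
\]
Choose $L$, and then $\kappa$, so that the coefficient on the right is at most $\eps/3$.

In case (i), replace $F_\Omega$ by a subanalytic function within $\eps/3$ of it, using Proposition \ref{stab}.

In case (ii), apply Proposition \ref{stab} to the family $\{p>0\}$, $p\in\mathcal P$. By Lemma \ref{poly}, $F_{O_-}\le F_\Omega\le F_{O_+}$ at $(x,Lr)$, and the parameters of $O_+$ and $O_-$ are at $\varrho$-distance at most $r$. Hence $F_{O_+}-F_\Omega\to0$ uniformly as $r\to0$. The same lemma gives $|b_{O_+}(x,r)-b(x,r)|\le r$. We may therefore replace $b$ by $b_{O_+}$, and $F_\Omega$ by a subanalytic approximation of $F_{O_+}$. The result is subanalytic in $(x,r,p)$.
\end{proof}

\section{Asymptotic behaviour of integrals of $\Lambda(x,r)^{-1}$}\label{s4}

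\subsection{Subanalytic domains}

For $0<\delta<1$ put
\[
V(r)=\int_{\{x\in\Omega:\ d_X(x,\partial\Omega)>r\}}\frac{dx}{\Lambda(x,r)},\qquad V_\delta(r)=\int_{\{x\in\Omega:\ b(x,r)>\delta\}}\frac{dx}{\Lambda(x,r)}.
\]

\begin{proposition}\label{order}
Let $\Omega$ be subanalytic. There are a rational $Q\in[n,ns]$ and an integer $d\in[0,n]$ such that $W(r)=r^{-Q}|\ln r|^d$ satisfies $V\approx W$ as $r\to0^+$. Also $V_\delta\approx W$ for each fixed $\delta$.
\end{proposition}
\begin{proof}
By Lemma \ref{clr}, $V_{1/2}\sim aW$ with $a>0$, $Q\in\mathbb Q$ and $d\ge0$. By \eqref{Lam}, $n\le Q\le ns$. From \eqref{bd} and the monotonicity of $\Lambda$ in $r$,
\[
V(Cr)\le V_\delta(r)\le V(c\delta r).
\]
The case $\delta=\frac12$ gives $V\approx W$, and then $V_\delta\approx W$ for every $\delta$.

It remains to show $d\le n$. Let $A=\{(x,r):x\in\Omega,\ 0<r<r_0,\ b(x,r)>\frac12\}$ with $r_0$ small. As $z\downarrow Q$,
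\[
\mathcal M(z):=\int_A\frac{r^{z-1}}{\Lambda(x,r)}\,dx\,dr=\int_0^{r_0}r^{z-1}V_{1/2}(r)\,dr\approx(z-Q)^{-d-1}.
\]
By the uniformization theorem \cite[Theorem 0.1]{BM}, $\overline A$ is the image of a compact analytic manifold of dimension $n+1$ under an analytic map. Discard the components on which the Jacobian vanishes identically, since they cover a null set. After resolution of singularities, the Jacobian and the pull-backs of $r$ and of $\sum_I\lambda_I^2r^{2d(I)}\approx\Lambda^2$ are monomials times units in each of finitely many charts. Almost every point of $A$ has at least one preimage and at most a fixed number of them.

Hence, for $Q<z<Q+1$, $\mathcal M(z)$ is comparable to a finite sum of products $\prod_{j=1}^{n+1}\int_0^1u^{a_jz+b_j-1}du$ with $a_j\ge0$. These are finite for all such $z$, so $a_jz+b_j\ge c(z-Q)$. Thus $\mathcal M(z)\le C(z-Q)^{-n-1}$, and $d\le n$.
\end{proof}

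\subsection{Integrands that depend on a smooth function}\label{s42}

In this subsection $W(r)=r^{-Q}|\ln r|^d$ is any function of this form with
\begin{equation}\label{OW}
\int_{U_0}\Lambda(x,r)^{-1}dx=O(W(r)).
\end{equation}
Apply resolution of singularities (\cite{Ati}, \cite[Proposition 4.2]{CCL}) to the $\lambda_I$ near each point of $\overline\Omega$. By compactness we get finitely many maps $\rho_i:[-1,1]^n\to U_0$, analytic near the cube, with these properties:
\begin{itemize}
\item their images cover $\overline\Omega$, and each $\rho_i$ is injective outside a null set;
\item $\det D\rho_i$, and each $\lambda_I\circ\rho_i$ that is not identically zero, is a monomial times a non-vanishing function.
\end{itemize}
Fix one such map $\rho$. On the cube consider the measure
\begin{equation}\label{mr}
m_r=\frac{|\det D\rho(u)|}{\Lambda(\rho(u),r)}\,du\approx\frac{|u^q|\,du}{\sum_I|u^{p_I}|r^{d(I)}}.
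\end{equation}
Its total mass is $O(W)$ by \eqref{OW}, and some $p_I$ is zero by (A.2). We first show that $m_r$ has little mass where a coordinate is small but not as small as a power of $r$.

\begin{lemma}\label{gap}
For each $j$, we have $\displaystyle\lim_{a\to0^+}\limsup_{r\to0^+}W(r)^{-1}m_r(\{r^a\le|u_j|\le a\})=0$.
\end{lemma}
\begin{proof}
Put $|u_i|=e^{-\sigma_i}$ and $\theta=\ln(1/r)$. On each orthant, $m_r\approx e^{\theta\psi(\sigma/\theta)}d\sigma$, where
\[
\psi(\sigma)=\min_I\big(\langle p_I-q-\mathbf 1,\sigma\rangle+d(I)\big),\qquad\sigma\in[0,\infty)^n,\quad\mathbf 1=(1,\dots,1).
\]
Since some $p_I$ is zero, $\psi(\sigma)\le ns-\sum\sigma_i$. So $\psi$ attains its maximum $\beta$ on a compact polytope $\Pi$, of dimension $k$ say. The function $\psi$ is Lipschitz. Hoffman's bound \cite{Hof} says that the distance to a polyhedron is at most a constant times the largest violation of its defining inequalities. Together these give
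\[
\beta\theta-\theta\psi(\sigma/\theta)\approx\dist(\sigma,\theta\Pi).
\]
Integrating over $\theta\Pi+[0,1]^n$, we see that the total mass is at least $ce^{\beta\theta}\theta^k$. Hence $e^{\beta\theta}\theta^k=O(W)$.

Write $\sigma=\theta\xi+\eta$, with $\xi$ in the affine hull of $\Pi$ and $\eta$ orthogonal to that hull. For $\theta\ge1$,
\[
m_r(\{r^a\le|u_j|\le a\})\le Ce^{\beta\theta}\theta^k\,\pi\big(\{\ln(1/a)\le\theta\xi_j+\eta_j\le a\theta\}\big),
\]
where $\pi=e^{-c|\eta|-c\dist(\xi,\Pi)}d\xi\,d\eta$ is a finite measure independent of $r$. If $\xi_j$ vanishes identically on the affine hull, the last factor is at most $\pi(\{\eta_j\ge\ln(1/a)\})$. Otherwise its upper limit as $\theta\to\infty$ is at most $\pi(\{0\le\xi_j\le a\})$, and $\pi(\{\xi_j=0\})=0$. Both bounds tend to zero with $a$.
\end{proof}

\begin{proposition}\label{smooth}
Assume \eqref{OW}, and let $T:\R^n\to\mathcal P$ be $C^\infty$. Let $H(x,r)$ be bounded, measurable in $x$, and zero for $x\notin\Omega$. Suppose that for every $\eps>0$ there is a bounded subanalytic $\Gamma$ such that, for small $r$,
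\[
|H(x,r)-\Gamma(x,r,p)|\le\eps\qquad\text{whenever }x\in\overline{U_0}\text{ and }|p-T(x)|\le r^{N_0+1}.
\]
Then $W(r)^{-1}\int H(x,r)\Lambda(x,r)^{-1}dx$ has a finite limit as $r\to0^+$.
\end{proposition}
\begin{proof}
Let $A_i$ be the set of $u\in[-1,1]^n$ such that $\rho_i(u)$ is not in the image of any $\rho_j$ with $j<i$. It is subanalytic. The integral is a finite sum of terms $\int1_A(u)H(\rho(u),r)\,dm_r$ with $(A,\rho)=(A_i,\rho_i)$, and we treat one of them.

Fix a small rational $a>0$. By Lemma \ref{gap}, we may discard the points at which $r^a\le|u_j|\le a$ for some $j$. After division by $W$, the upper limit of the error tends to zero with $a$. What remains is the disjoint union, over $\mathcal J\subset\{1,\dots,n\}$, of the sets
\[
\{|u_j|<r^a\text{ for }j\in\mathcal J,\quad a<|u_j|\le1\text{ for }j\notin\mathcal J\}.
\]
On such a set write $u=(y,z)$, where $z=(u_j)_{j\in\mathcal J}$. Choose an integer $N_1$ with $aN_1\ge N_0+1$. Let $p_y(z)$ be the Taylor polynomial of degree $N_1$ of $z\mapsto T(\rho(y,z))$ at $z=0$. For small $r$,
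\[
|p_y(z)-T(\rho(y,z))|\le Cr^{a(N_1+1)}\le r^{N_0+1}.
\]
So, with an error at most $C\eps W$, the integral over this set equals $\int v_y(r)\,dy$, where
\[
v_y(r)=\int_{\{|z_j|<r^a\ \forall j\}}1_A(y,z)\,\Gamma\big(\rho(y,z),r,p_y(z)\big)\frac{|\det D\rho(y,z)|}{\Lambda(\rho(y,z),r)}\,dz.
\]
For each fixed $y$, the integrand and the domain are subanalytic in $(z,r)$. By \eqref{mr}, the density of $m_r$ changes at most by a factor $C_a$ as $y$ varies in $\{a<|y_j|\le1\}$. Since the total mass is $O(W)$, we get $|v_y(r)|\le C_{a,\Gamma}W(r)$ uniformly in $y$. By Lemma \ref{clr}, $v_y(r)/W(r)$ converges for each $y$. By bounded convergence, so does $\int v_y(r)dy/W(r)$. (If $y$ or $z$ is absent, the corresponding integration is omitted.)

Letting $\eps\to0$ and then $a\to0$ shows that the upper and lower limits in the statement agree.
\end{proof}

\section{Proofs of main results}\label{s5}

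\subsection{Proof of Theorem \ref{thm1}}

Let $W$ be as in Proposition \ref{order}. The integral in the theorem is $\approx V(r)\approx W(r)$. By \eqref{low}, $\Theta_\Omega(r^2)\ge cV(L_0r)\ge cW(r)$.

For the upper bound, apply Proposition \ref{layer} with $\eps=2^{-ns-1}$, and use \eqref{gauss} outside the boundary layer. For small $r$,
\[
\Theta_\Omega(r^2)\le CV_{2\delta}(r)+\eps\,\Theta_\Omega(r^2/2)\le C'W(r)+\eps\,\Theta_\Omega(r^2/2).
\]
We iterate this inequality. For small $r$ we have $W(r/\sqrt2)\le2^{ns}W(r)$. By \eqref{gauss} and \eqref{Lam}, $\Theta_\Omega(r^2)\le Cr^{-ns}$, so $\eps^k\Theta_\Omega(2^{-k}r^2)\to0$ as $k\to\infty$. Hence $\Theta_\Omega(r^2)\le2C'W(r)$. \qed

\subsection{Proof of Theorem \ref{thm2}}

The assertions about $(Q_\Omega,d_\Omega)=(Q,d)$ follow from Proposition \ref{order}. For $f\in C(\overline\Omega)$ put
\[
\ell_r(f)=\frac1{W(r)}\int_\Omega f(x)h_\Omega(x,x,r^2)\,dx.
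\]
By Theorem \ref{thm1}, $\ell_r(1)\approx1$. Let $f$ be a polynomial with $|f|\le1$ on $\overline\Omega$, and let $\eps_1>0$. Proposition \ref{layer} gives $\delta$ such that, for small $r$,
\begin{equation}\label{red}
\Big|\ell_r(f)-\frac1{W(r)}\int_\Omega\frac{fH_\delta}{\Lambda}\,dx\Big|\le\eps_1\frac{\Theta_\Omega(r^2/2)}{W(r)}\le C\eps_1.
\end{equation}
By Proposition \ref{approx}(i), replacing $H_\delta$ by $\Gamma$ causes a further error of at most $\eps V_\delta/W\le C_\delta\eps$. The integral $\int_\Omega f\Gamma\Lambda^{-1}dx$ is $O(W)$ and has a subanalytic integrand. By Lemma \ref{clr}, its quotient by $W$ converges. Therefore
\[
\limsup_{r\to0^+}\ell_r(f)-\liminf_{r\to0^+}\ell_r(f)\le C\eps_1+C_\delta\eps.
\]
Let $\eps\to0$ and then $\eps_1\to0$. This shows that $\ell_r(f)$ converges for every polynomial $f$, and by density for every $f\in C(\overline\Omega)$.

The limit is a positive functional that is non-zero at $f=1$. Write it as $2^d\Gamma_E(\frac Q2+1)\int f\,d\mu_\Omega$, where $\Gamma_E$ is Euler's function. For $f>0$ this means
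\[
\sum_ke^{-t\lambda_k}\int_\Omega f\phi_k^2\,dx\sim\Gamma_E\big(\tfrac Q2+1\big)\,t^{-Q/2}|\ln t|^d\int f\,d\mu_\Omega\qquad\text{as }t\to0^+.
\]
Karamata's theorem \cite[Theorem 1.7.1]{BGT} gives \eqref{local} for $f>0$, and linearity gives it for all $f$. The case $f=1$ is the formula for $N(\lambda)$. It implies $k\sim C_\Omega\lambda_k^{Q/2}(\ln\lambda_k)^d$, hence $\ln\lambda_k\sim\frac2Q\ln k$, and the formula for $\lambda_k$ follows. \qed

\subsection{Proof of Theorem \ref{thm3}}

We may enlarge $K_0$ to a finite union of closed balls in $\Omega$. By Lemma \ref{clr}, $\int_{K_0}\Lambda^{-1}dx\approx W(r)=r^{-Q}|\ln r|^d$ for some $Q\in\mathbb Q$ and some integer $d\ge0$. By \eqref{int}, the integrals of $\Lambda^{-1}$ over $\Omega$ and over $U_0$ have the same order. So \eqref{OW} holds, and \eqref{gauss} and \eqref{low} give $\Theta_\Omega(r^2)\approx W(r)$.

If $\Omega$ is subanalytic, we conclude by Theorem \ref{thm2}. If $\partial\Omega$ is $C^\infty$, then \eqref{red} still holds by Proposition \ref{layer}. By Proposition \ref{approx}(ii), Proposition \ref{smooth} applies to $H=fH_\delta$ for every polynomial $f$. Hence $\ell_r(f)$ converges, and we finish as in the proof of Theorem \ref{thm2}.

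Finally, let $X$ be homogeneous and $0\in\Omega$. Choose $t\in(0,1)$ such that $K_0:=\delta_t(\overline{U_0})\subset\Omega$. Dilation and doubling give
\[
\int_{K_0}\frac{dx}{|B(x,r)|}=\int_{U_0}\frac{dy}{|B(y,r/t)|}\ge c_t\int_{U_0}\frac{dy}{|B(y,r)|},
\]
which is \eqref{int}. The indexes are then $(Q_0,d_0)$ by \cite[Theorem 1.2]{CCL}. \qed

\section{Some examples}\label{s6}

The following three examples prove Theorem \ref{thm4}.

\begin{example}[Finite smoothness is not enough]
Let $X=(\partial_1,\partial_2,x_1x_2\partial_3)$, with weights $(1,1,3)$. Then
\[
\Lambda(x,r)\approx r^3(|x_1|+r)(|x_2|+r),
\]
so $(Q_0,d_0)=(3,2)$ and $W(r)=r^{-3}|\ln r|^2$.

Let $\Omega_0$ be a bounded $C^\infty$ domain that contains the origin and coincides with $\{x_2>0\}$ near the box $\mathcal B=[-1,1]^2\times[2,5]$. Take $\beta\in C_0^\infty((-1,1)\times(2,5))$ with $0\le\beta\le\frac12$ and $\beta=\frac12$ on $[-\frac12,\frac12]\times[3,4]$. For $\sigma:\R\to[0,1]$ set
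\[
\Omega_\sigma=\Omega_0\cup\{x\in\mathcal B:\ x_2>-\beta(x_1,x_3)\,x_1^{2l}\,\sigma(x_1)\}.
\]
The choices $\sigma\equiv0$ and $\sigma\equiv1$ give $C^\infty$ domains $\Omega_0\subset\Omega_1$. By the proof of Theorem \ref{thm3}, $\Theta_{\Omega_i}(r^2)/W(r)\to c_i$ for $i=0,1$.

We claim that $c_1>c_0$. Consider
\[
A_r=\{0<x_1<\tfrac14,\ \ |x_3-\tfrac72|<\tfrac14,\ \ -\tfrac14x_1^{2l}<x_2<-2L_0r\}\subset\Omega_1\setminus\Omega_0.
\]
If $x\in A_r$, then $x_1^{2l}>8L_0r$. So for small $r$, every $y\in B(x,L_0r)$ satisfies $y_2>-\frac38x_1^{2l}>-\frac12y_1^{2l}$ and lies in $\Omega_1$. By \eqref{low} and monotonicity of the kernels,
\[
\Theta_{\Omega_1}(r^2)-\Theta_{\Omega_0}(r^2)\ge c\int_{A_r}\frac{dx}\Lambda\ge\frac c{r^3}\int_{r^{1/(4l)}}^{1/4}\frac{dx_1}{x_1}\int_{2L_0r}^{\sqrt r/4}\frac{d\xi}\xi\ge cW(r).
\]
This proves the claim.

Now let $a_k=e^{-k!}$ and $r_k=2a_{k+1}$ for $k\ge2$. Choose $\sigma$ even and smooth away from $0$, with $|\sigma^{(j)}(x_1)|\le C_j|x_1|^{-j}$, such that on $[r_k,a_k]$ it equals $i(k):=k\bmod2$. Then $x_1^{2l}\sigma(x_1)$ is $C^{2l-1}$, so $\Omega_\sigma$ is a $C^l$ domain.

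Fix $L\ge1$ and let $k$ be large. If $2Lr_k<|x_1|<a_k/2$, then $\Omega_\sigma$ and $\Omega_{i(k)}$ coincide in $B(x,Lr_k)$. By \eqref{loc}, their diagonal heat kernels at $(x,r_k^2)$ differ by at most $Ce^{-cL^2}/\Lambda(x,r_k)$. Over the remaining points of $\Omega_1$, the integral of $\Lambda(x,r_k)^{-1}$ is at most
\[
Cr_k^{-3}|\ln r_k|\,(\ln L+k!)=o(W(r_k)).
\]
Letting $k\to\infty$ and then $L\to\infty$, we get $\Theta_{\Omega_\sigma}(r_k^2)/W(r_k)-c_{i(k)}\to0$. So $\Theta_{\Omega_\sigma}(r^2)/W(r)$ has no limit. By the Abelian part of Karamata's theorem, neither has $N(\lambda)/(\lambda^{3/2}(\ln\lambda)^2)$, which is bounded. This proves (a).
\end{example}

\begin{example}[Failure of the Fefferman--Phong estimate]
Let $X=(\partial_1,x_1^2\partial_2,(x_1^6+x_2^2)^2\partial_3)$, with weights $(1,3,13)$, and let $\Omega=\{x_1^2+x_3^2<2x_2-x_2^2\}$.

The set $\{x\in\Omega:x_2<r^3\}$ has volume $\approx r^6$, and $|x_1|\le r$ on it for small $r$. By homogeneity and translation invariance in $x_3$, we have $|B(x,r)|\le Cr^{17}$ on this set. Hence
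\[
\int_\Omega\frac{dx}{|B(x,r)|}\ge cr^{-11}.
\]
On the other hand, if $x\in\Omega$ and $d_X(x,\partial\Omega)>r$, then $x\pm re_1\in\Omega$, and so $x_2>r^2/2$. The triples $(X_1,X_2,X_3)$ and $(X_1,[X_1,[X_1,X_2]],X_3)$ give $\Lambda(x,r)\ge cr^3(x_1^2+r^2)x_2^4$. Since $|x_3|<\sqrt{2x_2}$ in $\Omega$, Theorem \ref{thm1} yields
\[
\Theta_\Omega(r^2)\le\frac C{r^3}\int_\R\frac{dx_1}{x_1^2+r^2}\int_{r^2/2}^2x_2^{-7/2}\,dx_2\le Cr^{-9}.
\]
Thus $N(\lambda)\le e\,\Theta_\Omega(1/\lambda)\le C\lambda^{9/2}$, which proves (b). In particular, the hypothesis $0\in\Omega$ cannot be removed from \cite[Theorem 1.1]{CCL}.
\end{example}

\begin{example}[A fractional power of the logarithm]
Let $X=(\partial_1,x_1^2\partial_2)$, so that $\Lambda(x,r)\approx r^2(x_1^2+r^2)$. Let $\Omega\subset\{x_1>0\}$ be a bounded $C^\infty$ domain whose closure meets $\{x_1=0\}$ only at the origin, and which equals $\{x_1>e^{-1/x_2^2}\}$ near the origin. By \eqref{gauss},
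\[
\Theta_\Omega(r^2)\le\frac C{r^2}\int_{-1}^1\frac{dx_2}{e^{-1/x_2^2}+r}\le Cr^{-3}|\ln r|^{-1/2},
\]
because $e^{-1/x_2^2}>r^{1/4}$ when $|x_2|>2|\ln r|^{-1/2}$. Conversely, if $2L_0r<x_1<3L_0r$ and $|x_2|<\frac12|\ln r|^{-1/2}$, then $B(x,L_0r)\subset\Omega$ for small $r$. Integrating \eqref{low} over these points gives $\Theta_\Omega(r^2)\ge cr^{-3}|\ln r|^{-1/2}$. This proves (c).
\end{example}

\end{document}
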